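\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\Gad}{\mathbf G^{\mathrm{ad}}}
\newcommand{\cH}{\mathcal H}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\PL}{\mathrm{PL}}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}

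\begin{document}

\title[Failure of Virtual PL Rigidity]{Failure of Virtual PL Rigidity for Irreducible Locally Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the Hauptvermutung can fail in every finite cover of a closed locally symmetric space, even when the isometry group of its universal cover is simple.
\end{abstract}

\maketitle

\section{Introduction}

Two closed smooth manifolds are {\em PL commensurable} if they have finite covers whose smooth triangulations are PL homeomorphic. Manifolds with diffeomorphic finite covers are in particular PL commensurable. We call a closed smooth manifold $M$ {\em virtually PL rigid} if every smooth manifold homeomorphic to a finite cover of $M$ is PL commensurable with $M$.

By a theorem of Farrell and Jones \cite{FJ93}, a closed nonpositively curved manifold of dimension at least $5$ is determined up to homeomorphism by its fundamental group. Its smooth and PL types are not so determined. Exotic smoothings were found for hyperbolic manifolds in \cite{FJ89} and in higher rank in \cite{Ok}, and exotic triangulations of hyperbolic manifolds in \cite{On}. However, exotic structures tend to disappear in finite covers. This always happens for a connected sum with an exotic sphere. In dimensions at least $5$ it happens for every smoothing of a torus \cite[\S 15A]{Wa} and, by a theorem of J.~F.~Davis \cite[Appendix]{FKS}, of a nilmanifold. One is led to ask whether irreducible locally symmetric spaces behave in the same way, at least in the PL category. We show that they do not.

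\begin{theorem}\label{main}
Let $X$ be the symmetric space of one of the following simple Lie groups:
\begin{enumerate}
\item the split real form $F_{4(4)}$ of $F_4$, so that $\dim X=28$;
\item $\SO(p,q)$, where $p,q\geq 7$ and $p+q$ is odd.
\end{enumerate}
Let $M$ be any closed Riemannian manifold with universal cover $X$. Then there are smooth manifolds $N_1,N_2,\dots$, each homeomorphic to a finite cover of $M$, such that no two of $M,N_1,N_2,\dots$ are PL commensurable.
\end{theorem}

Thus no such $M$ is virtually PL rigid. Gromov's rigidity theorem \cite{BGS} says that a closed nonpositively curved manifold with the fundamental group of a closed irreducible locally symmetric space of higher rank is homothetic to that space. This gives the following consequence.

\begin{corollary}
Each $N_i$ is homeomorphic to an irreducible locally symmetric space of noncompact type, but it is not PL commensurable with any nonpositively curved Riemannian manifold. In particular, no finite cover of $N_i$ has a metric of nonpositive curvature.
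\end{corollary}

PL structures on $M$ are classified by $H^3(M;\F_2)$, and the main work goes into a statement about this group.

\begin{theorem}\label{coh}
For $M$ as in Theorem \ref{main}, the direct limit of the groups $H^3(M';\F_2)$ over all finite covers $M'$ of $M$ is infinite dimensional. It contains infinitely many reductions of integral classes that are pairwise inequivalent under the commensurator of $\pi_1M$.
\end{theorem}

Davis proved his theorem by showing that every class of positive degree with finite coefficients dies in a finite cover. That property, which is Serre's goodness, fails for lattices with the congruence subgroup property \cite{GJZ}. The closest earlier results concern degree two. Deligne \cite{De} found classes in $H^2$ that survive on all subgroups of finite index, and Hill \cite{Hi} showed that there are infinitely many of them whenever the congruence kernel is finite. But $\pi_2(\Top/O)=0$, so these classes do not themselves define exotic structures. They can be multiplied on a product of several manifolds, but this only reaches even degrees and says nothing about an irreducible lattice. We know of no earlier construction of persistent classes in $H^3(\,\cdot\,;\F_2)$ for a cocompact irreducible lattice.

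We now outline the argument. Following Hill, we take a class of degree three on a finite congruence quotient which vanishes on the lattice, and transgress it to a class $x$ of degree two on a congruence cover. Our class is the Bockstein of $x$. To see that it survives modulo $2$, we need in every deeper cover a $2$-cycle $z$ of order two in homology on which $x$ does not vanish. The source of this torsion is an involution $e$ which is central in each of two commuting subgroups. The first subgroup, of type $C_3$, supplies a cycle with $ez=-z$. The second has connected arithmetic quotients, and this forces $ez$ to be homologous to $z$. Hence $2z$ bounds. The principle that a commuting subgroup acts trivially on completed homology also occurs in the stability theorem of Calegari and Emerton \cite{CE}. Here we use it without any form of homological stability.

Section \ref{prelim} collects the facts we need from smoothing theory and about arithmetic groups. The two commuting subgroups are constructed in Section \ref{pairs}, the cycles in Section \ref{cycles}, and the cohomology classes in Section \ref{classes}. In Section \ref{final} we separate the classes under the commensurator and prove both theorems.

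{\it Epilogue}: The hypothesis on $X$ is used to find the commuting subgroups, and we have not found suitable ones in groups of type $A$ or $C$. We also have no reason to think that $28$ is the lowest dimension in which the conclusion holds. So the following remains open.

\begin{question}
Does virtual PL rigidity fail for all closed manifolds covered by $\SL(n,\R)/\SO(n)$ when $n$ is large?
\end{question}

\section{Preliminaries}\label{prelim}

Homology has integer coefficients unless others are indicated, and chains are singular chains.

\subsection{Smooth and PL structures}

Let $M$ be a closed smooth manifold of dimension at least $5$. A {\em smoothing} of $M$ is a smooth manifold $N$ with a homeomorphism $h:N\to M$. By Kirby and Siebenmann \cite{KS}, concordance classes of smoothings correspond to $[M,\Top/O]$, and concordance classes of PL structures correspond to
\[
[M,\Top/\PL]=H^3(M;\F_2).
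\]
Both correspondences are natural for diffeomorphisms and coverings. We write $\kappa(N,h)\in H^3(M;\F_2)$ for the class of the PL structure underlying a smoothing. The next two lemmas are standard, and we give the short proofs.

\begin{lemma}\label{realize}
For every $y\in H^3(M;\Z)$ there is a smoothing $(N,h)$ such that $\kappa(N,h)$ is the reduction of $y$ modulo $2$.
\end{lemma}

\begin{proof}
The fibration $\Top/O\to G/O\to G/\Top$ gives a map $\Omega(G/\Top)\to\Top/O$. It is onto on $\pi_3$ because $\pi_3(G/O)=0$. After localization at $2$, the space $G/\Top$ is a product of Eilenberg--MacLane spaces, with $\pi_4=\Z_{(2)}$ \cite[Chapter 7]{MM}. The space $\Top/O$ is simply connected with finite homotopy groups, so it is the product of its localizations. We therefore get a map
\[
K(\Z,3)\to\Omega(G/\Top)_{(2)}\to(\Top/O)_{(2)}\to\Top/O
\]
which is onto on $\pi_3$. Since $\Top/O\to\Top/\PL=K(\F_2,3)$ is an isomorphism on $\pi_3$, the composite $K(\Z,3)\to K(\F_2,3)$ is reduction modulo $2$. Composing with $y:M\to K(\Z,3)$ gives the smoothing.
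\end{proof}

\begin{lemma}\label{rigid}
Suppose that $M$ is nonpositively curved. Let $(N,h)$ and $(N',h')$ be smoothings, and let $g:N\to N'$ be a PL homeomorphism with $h'g$ homotopic to $h$. Then $\kappa(N,h)=\kappa(N',h')$.
\end{lemma}

\begin{proof}
A homotopy from $h$ to $h'g$ defines a homotopy equivalence $N\times[0,1]\to M\times[0,1]$ which is a homeomorphism on the boundary. By \cite[Theorem 0.1]{FJ93}, any such map is homotopic relative to the boundary to a homeomorphism. This is a concordance between the PL structures $(N,h)$ and $(N,h'g)$. The second of these equals $(N',h')$ because $g$ is PL.
\end{proof}

\subsection{Arithmetic manifolds}\label{arith}

From now on $M$ and $X$ are as in Theorem \ref{main}. By the arithmeticity theorem \cite{Ma}, there are a totally real number field $F$, a real place $v_0$, and a simply connected, absolutely almost simple $F$-group $\bG$ with the following properties. The group $\bG(F_{v_0})$ is $F_{4(4)}$ or $\Spin(p,q)$, the group $\bG$ is compact at all other real places, and $\pi_1M$ is commensurable with the image of an arithmetic subgroup of $\bG(F)$. Since $\bG$ has type $F_4$ or $B_n$, its automorphism group is its adjoint group $\Gad$, and the isometry group of $X$ is $\Gad(F_{v_0})$. The commensurator of $\pi_1M$ in this isometry group is $\Gad(F)$ \cite{Bo}.

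Let $\A$ be the ring of finite adeles of $F$. Consider a simply connected semisimple $F$-group $\bH$ which is compact at the real places other than $v_0$, and whose simple factors are noncompact at $v_0$. Let $X_\bH$ be the symmetric space of $\bH(F_{v_0})$. A {\em level} is a compact open subgroup $U\subset\bH(\A)$ such that $\Gamma_U=\bH(F)\cap U$ is torsion free. Set
\[
M^\bH_U=\bH(F)\backslash\big(X_\bH\times\bH(\A)\big)/U .
\]
By strong approximation \cite[Theorem 7.12]{PlR}, $\bH(F)$ is dense in $\bH(\A)$. Hence $M^\bH_U=\Gamma_U\backslash X_\bH$ is {\em connected}, and conjugates of levels are levels. An element $g\in\bH(\A)$ defines an isometry
\[
M^\bH_U\to M^\bH_{gUg^{-1}},\qquad [x,h]\mapsto[x,hg^{-1}].
\]
If $U'$ is an open normal subgroup of $U$, then $M^\bH_{U'}\to M^\bH_U$ is a regular covering whose deck group $U/U'$ acts in this way.

We write $M_U$ for $M^\bG_U$ and put
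\[
\cH=\varinjlim_U H^3(M_U;\F_2).
\]
Each $\varphi\in\Gad(F)$ defines isometries $M_U\to M_{\varphi(U)}$ by $[x,h]\mapsto[\varphi x,\varphi(h)]$. So both $\bG(\A)$ and $\Gad(F)$ act on $\cH$.

\subsection{The congruence subgroup property}

\begin{theorem}\label{csp}
Let $\bH$ as above be absolutely almost simple of type $B_n$ or $C_n$ with $n\ge2$, or of type $F_4$. Suppose that $\bH(F_{v_0})$ has real rank at least $2$ and nontrivial fundamental group. Then every subgroup of finite index in $\Gamma_U$ contains $\Gamma_{U'}$ for some level $U'$.
\end{theorem}

This combines several known results, which are surveyed in \cite{PR10}. For these types the congruence kernel is central, by work of Kneser \cite{Kn}, Rapinchuk and Tomanov, and the Margulis--Platonov conjecture holds. The kernel is then dual to the metaplectic kernel \cite[Theorem 2]{PR10}. The latter vanishes when the group has nontrivial fundamental group at a real place \cite{PR96}.

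The theorem applies when $\bH(F_{v_0})$ is $F_{4(4)}$, $\Spin(p,q)$ or $\Sp(6,\R)$. In particular, the manifolds $M_U$ are cofinal among the finite covers of $M$, and $\cH$ is the direct limit in Theorem \ref{coh}.

\section{Commuting subgroups with a common involution}\label{pairs}

\begin{proposition}\label{pair}
There are simply connected semisimple $F$-groups $\bH_1,\bH_2$, an $F$-homomorphism $j:\bH_1\times\bH_2\to\bG$ with finite kernel, and an involution $\iota\in\bG(F)$ such that:
\begin{enumerate}
\item $\bH_1(F_{v_0})\cong\Sp(6,\R)$, and all simple factors of $\bH_2$ are noncompact at $v_0$;
\item $\iota=j(\iota_1,1)=j(1,\iota_2)$ for central involutions $\iota_i\in\bH_i(F)$;
\item $\bG$ has an orthogonal representation $V$ over $F$ in which the $(-1)$-eigenspace of $\iota$ has dimension $12$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $a\in F$ which is positive at $v_0$ and negative at the other real places. The quaternion algebra $D=(-1,a)_F$ is split at $v_0$ and definite at the other real places.

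{\bf Type $B_n$.} Here $\bG=\Spin(V)$ for a quadratic space $V$. After scaling, $V$ is positive definite at the real places other than $v_0$. Let $W=D^3$, with the quadratic form $\sum\bar x_ix_i$. It has signature $(6,6)$ at $v_0$ and is positive definite at the other real places. Since $p,q\geq7$, the space $W$ embeds in $V$ at every real place. Since $\dim V-\dim W\geq3$, it also embeds at every finite place, and hence over $F$ \cite[63:21 and 66:3]{OM}. The complement $W^\perp$ has dimension at least $3$ and is indefinite at $v_0$. Choose a nondegenerate $3$-dimensional subspace $W'\subset W^\perp$ which is indefinite at $v_0$.

Let $\bH_1$ be the unitary group of the Hermitian form $\sum\bar x_iy_i$ on $D^3$. It is an $F$-form of $\Sp_6$ which is split at $v_0$. Let $\bH_2=\SL_1(D)\times\Spin(W')$. The group $\bH_1$ acts on $W$ from the left, $d\in\SL_1(D)$ acts on $W$ by $x\mapsto xd^{-1}$, and $\Spin(W')$ acts on $W'$. These actions commute. The resulting homomorphism to $\SO(V)$ lifts to a homomorphism $j$ into $\Spin(V)$, since its source is simply connected.

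Put $\iota_1=-1\in\bH_1(F)$ and $\iota=j(\iota_1,1)$. Both $\iota$ and the image of $-1\in\SL_1(D)$ act as $-1$ on $W$ and trivially on $W^\perp$. So they differ by an element of the kernel of $\Spin(V)\to\SO(V)$. This kernel is the image of the center of $\Spin(W')$, which gives $\iota_2$. We note for later use that $\iota$ is a central element of $\Spin(W)$.

{\bf Type $F_4$.} By the Hasse principle \cite[Theorem 6.6]{PlR}, an $F$-form of $F_4$ is determined by its real forms. Let $C=D\oplus D\ell$, with $\ell^2=-1$, be the octonion algebra obtained by doubling $D$. It is split at $v_0$ and definite at the other real places. Hence $\bG=\Aut(V)$, where $V$ is the Albert algebra of Hermitian $3\times3$ matrices over $C$. The trace form makes $V$ an orthogonal representation.

Let $\iota$ be induced by the automorphism $x+y\ell\mapsto x-y\ell$ of $C$. It fixes the subalgebra $V_0$ of Hermitian matrices over $D$ and acts as $-1$ on a complement of dimension $12$. Over an algebraic closure, the centralizer of $\iota$ is $(\Sp_6\times\SL_2)/\{\pm(1,1)\}$, and the central involution of each factor maps to $\iota$; see \cite[\S 2.11]{Yo}. Let $\bH_1\times\bH_2$ be the simply connected cover of this centralizer over $F$, with $\bH_1$ of type $C_3$. The adjoint group of $\bH_1$ is $\Aut(V_0)$. The group $\bH_2$ is $\SL_1(D)$, acting through the automorphisms of $C$ that fix $D$. Both groups are split at $v_0$ because $D$ is.
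\end{proof}

Fix a level $K=\prod_vK_v$ of $\bG$ such that $M_K$ covers $M$. For a finite place $v$ with residue field $k_v$, let $e_v\in\bG(\A)$ be the involution equal to $\iota$ at $v$ and to $1$ elsewhere. All but finitely many $v$ are {\em good} in the following sense:
\begin{itemize}
\item $k_v$ has odd order at least $5$;
\item $K_v$ is hyperspecial and contains $\iota$;
\item $V$ reduces to an orthogonal representation of the finite quotient $Q_v=\bG(k_v)$ of $K_v$, in which $\iota$ has a $(-1)$-eigenspace of dimension $12$.
\end{itemize}

If $e$ is an element of a group $Q$ with $e^2=1$, we write $[e]\in H_3(Q)$ for the image of the generator of $H_3(\Z/2)=\Z/2$ under the corresponding homomorphism $\Z/2\to Q$.

\begin{lemma}\label{finite}
If $v$ is good, then $[\iota]\neq0$ in $H_3(Q_v)$.
\end{lemma}

\begin{proof}
The Brauer lift of an orthogonal representation in odd characteristic is a virtual real representation \cite[\S5]{Qu}. Let $\rho$ be the lift of the reduction of $V$. The group $Q_v$ is a universal Chevalley group of type $F_4$ or $B_n$ over a field with at least $5$ elements. So it is perfect and has trivial Schur multiplier \cite{St}. Thus $w_1(\rho)=w_2(\rho)=0$, and $\rho$ is spin. Consequently $w_4(\rho)$ is the reduction of an integral class, namely the pullback of the generator of $H^4(B\!\Spin;\Z)$.

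The restriction of $\rho$ to $\langle\iota\rangle$ is the sum of a trivial representation and $12$ copies of the sign representation. Its total Stiefel--Whitney class is $(1+t)^{12}$, where $t$ generates $H^1(\Z/2;\F_2)$. As $\binom{12}{4}=495$ is odd, the restriction map $H^4(Q_v;\Z)\to H^4(\langle\iota\rangle;\Z)$ is nonzero. For a finite group $Q$ there is a natural isomorphism $H^4(Q;\Z)\cong\Hom(H_3(Q),\Q/\Z)$, and the lemma follows.
\end{proof}

\section{Three-cycles in the congruence tower}\label{cycles}

Let $e\in\bG(\A)$ be an involution. A level normalized by $e$ is called an {\em $e$-level}. Every level $U$ contains the $e$-level $U\cap eUe$. If $U$ is an $e$-level, then $e$ acts on $M_U$.

\begin{definition}
An {\em $e$-chain} in $M_U$ consists of a point $a_0$ and integral chains $a_1,a_2,a_3$ of degrees $1,2,3$ such that
\[
\partial a_1=(e-1)a_0,\qquad \partial a_2=(e+1)a_1,\qquad \partial a_3=2(e-1)a_2 .
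\]
\end{definition}

The chain $a_3$ is a cycle modulo $2$, so it can be paired with $H^3(M_U;\F_2)$. If $U'\subset U$ are $e$-levels, then an $e$-chain in $M_{U'}$ projects to an $e$-chain in $M_U$. The following proposition is the central step of the proof.

\begin{proposition}\label{exist}
Let $v$ be a finite place and $e=e_v$. Then $M_U$ contains an $e$-chain for every $e$-level $U$.
\end{proposition}

\begin{proof}
Choose levels $U_i\subset\bH_i(\A)$ with $j(U_1\times U_2)\subset U$, and put $Y_i=M^{\bH_i}_{U_i}$. The image under $j$ of a maximal compact subgroup of $(\bH_1\times\bH_2)(F_{v_0})$ fixes a point of $X$. So there is a $j$-equivariant map $\psi:X_{\bH_1}\times X_{\bH_2}\to X$. It induces a map
\[
J:Y_1\times Y_2\to M_U,\qquad J([x_1,h_1],[x_2,h_2])=[\psi(x_1,x_2),j(h_1,h_2)].
\]
Let $\epsilon_i\in\bH_i(\A)$ be equal to $\iota_i$ at $v$ and to $1$ elsewhere. It is central, so it acts on $M^{\bH_i}_{U'}$ for every level $U'$. Proposition \ref{pair}(2) gives
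\begin{equation}\label{two}
J(\epsilon_1m_1,m_2)=e\,J(m_1,m_2)=J(m_1,\epsilon_2m_2).
\end{equation}

{\bf Step 1}: We construct the chains of degree at most two in $Y_1$. The fundamental group $\Gamma_{U_1}$ of $Y_1$ is a lattice in $\Sp(6,\R)$. By Kazhdan's property (T), its commutator subgroup has finite index. By Theorem \ref{csp}, this subgroup contains $\Gamma_{U_1'}$ for some level $U_1'\subset U_1$. Hence the covering $Y_1'=M^{\bH_1}_{U_1'}\to Y_1$ induces the zero map on $H_1$.

Choose a point of $Y_1'$ and a path from it to its image under $\epsilon_1$. Applying $\epsilon_1+1$ to this path gives a $1$-cycle, whose image in $Y_1$ is a boundary. We obtain a point $b_0$ and chains $b_1,b_2$ in $Y_1$ with
\[
\partial b_1=(\epsilon_1-1)b_0,\qquad\partial b_2=(\epsilon_1+1)b_1 .
\]
Then $z=(\epsilon_1-1)b_2$ is a cycle, and $\epsilon_1z=-z$.

{\bf Step 2}: We show that $2z$ bounds in $M_U$. Fix $m_2\in Y_2$ and let $J_0=J(\,\cdot\,,m_2)$. Since $Y_2$ is connected, there is a path from $m_2$ to $\epsilon_2m_2$. By \eqref{two}, this path gives a homotopy from $J_0$ to $J_0\circ\epsilon_1$. Therefore $J_0z$ is homologous to $J_0\epsilon_1z=-J_0z$, and there is a chain $a_3$ with $\partial a_3=2J_0z$.

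Put $a_i=J_0b_i$ for $i\le2$. Since $J_0\circ\epsilon_1=e\circ J_0$, these chains form an $e$-chain.
\end{proof}

\begin{definition}
A class $\eta\in\cH$ {\em detects} an involution $e\in\bG(\A)$ if, for every $e$-level $U$ and every $y\in H^3(M_U;\F_2)$ representing $\eta$, some $e$-chain in $M_U$ satisfies $\langle y,a_3\rangle=1$.
\end{definition}

The zero class detects no involution. The definition is also natural: if $\eta$ detects $e$, then $g\eta$ detects $geg^{-1}$ for $g\in\bG(\A)$, and $\varphi\eta$ detects $\varphi(e)$ for $\varphi\in\Gad(F)$.

\section{Cohomology classes from finite quotients}\label{classes}

Suppose that $H_3(M_K)$ is generated by $r$ elements. Let $T$ be a set of $r+1$ good places, let $Q=\prod_{v\in T}Q_v$, and let $U_T$ be the kernel of the surjection $K\to Q$. We write $\bar g$ for the image in $Q$ of $g\in K$. The covering $M_{U_T}\to M_K$ is regular with group $Q$. It is classified by a map $f:M_K\to BQ$, which is covered by an equivariant map $\Phi:M_{U_T}\to EQ$.

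By Lemma \ref{finite} and projection to the factors, the classes $[\bar e_v]$ with $v\in T$ generate a subgroup $(\Z/2)^{r+1}$ of $H_3(Q)$. The abelian group $f_*H_3(M_K)$ is generated by $r$ elements, so it cannot contain this subgroup. Hence there are a place $v(T)\in T$ and a homomorphism $\chi:H_3(Q)\to\Q/\Z$ such that
\begin{equation}\label{chi}
\chi\circ f_*=0\qquad\text{and}\qquad\chi([\bar e_{v(T)}])\neq0 .
\end{equation}

Since $\Q/\Z$ is injective, we may view $\chi$ as a class in $H^3(BQ;\Q/\Z)$ with $f^*\chi=0$. Represent it by a $Q$-invariant cocycle $c$ on $EQ$. Then $\Phi^*c=\delta s'$ for a $Q$-invariant $2$-cochain $s'$ on $M_{U_T}$. As $EQ$ is contractible, we also have $c=\delta s$ for a $2$-cochain $s$ on $EQ$, which need not be invariant. The difference
\[
x=\Phi^*s-s'
\]
is a $2$-cocycle on $M_{U_T}$ with values in $\Q/\Z$. This is a cochain version of the transgression used in \cite{Hi}. Lift $x$ to a $\Q$-valued cochain $\tilde x$, and let
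\[
y_T=[\delta\tilde x]\in H^3(M_{U_T};\Z)
\]
be the Bockstein of $x$. We denote its reduction modulo $2$ by $\bar y_T$, and the image of $\bar y_T$ in $\cH$ by $\eta_T$.

\begin{lemma}\label{pairing}
Let $e\in K$ be an involution and let $(a_0,\dots,a_3)$ be an $e$-chain in $M_{U_T}$. Then $\langle\bar y_T,a_3\rangle=1$ if and only if $\chi([\bar e])\neq0$.
\end{lemma}

\begin{proof}
The chain $z=(e-1)a_2$ is a cycle, so $\Phi z=\partial u$ for a $3$-chain $u$ in $EQ$. The standard free resolution of $\Z$ over $\Z[\Z/2]$ has one generator in each degree, and its first differentials are $e-1$, $e+1$, $e-1$. Sending its first four generators to $\Phi a_0,\Phi a_1,\Phi a_2,u$ defines, in degrees at most $3$, an augmentation preserving equivariant chain map to the chains of $EQ$. Since $EQ$ is contractible, this map extends to all degrees, and it computes the map $H_*(\Z/2)\to H_*(Q)$ defined by $\bar e$. So the image of $u$ in $BQ$ is a cycle representing $[\bar e]$.

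We have $s'(z)=0$ because $s'$ is invariant. It follows that
\[
x(z)=s(\partial u)=c(u)=\chi([\bar e])\in\tfrac12\Z/\Z .
\]
Finally, $\delta\tilde x(a_3)=\tilde x(\partial a_3)=2\tilde x(z)$. This integer is odd exactly when $x(z)\neq0$.
\end{proof}

\begin{proposition}\label{eta}
The class $\eta_T$ has the following properties.
\begin{enumerate}
\item It is fixed by $K$.
\item It detects $e_{v(T)}$. In particular, $\eta_T\neq0$.
\item If $w\notin T$ is a finite place, it detects no involution in $K_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $g\in Q$, the cochain $g^*s-s$ is a cocycle on $EQ$, hence a coboundary. So $g^*x-x=\Phi^*(g^*s-s)$ is a coboundary as well.

(2) Put $e=e_{v(T)}$, and let $y$ represent $\eta_T$ at an $e$-level $U$. Choose an $e$-level $U'\subset U\cap U_T$ at which $y$ and $\bar y_T$ have the same pullback. By Proposition \ref{exist} there is an $e$-chain in $M_{U'}$. Its projection to $M_{U_T}$ pairs nontrivially with $\bar y_T$, by Lemma \ref{pairing} and \eqref{chi}. Hence its projection to $M_U$ pairs nontrivially with $y$.

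(3) An involution $e\in K_w$ has $\bar e=1$, so $[\bar e]=0$. By Lemma \ref{pairing}, every $e$-chain in $M_{U_T}$ pairs trivially with $\bar y_T$.
\end{proof}

\section{Commensurators and the Proof of Theorem \ref{main}}\label{final}

Proposition \ref{eta}(2) already gives one manifold which is not PL commensurable with $M$. To get infinitely many, we must take into account all isometries between finite covers of $M$.

\begin{proposition}\label{separate}
If $T$ and $T'$ are disjoint sets of $r+1$ good places, then $\varphi\eta_T\neq\eta_{T'}$ for every $\varphi\in\Gad(F)$.
\end{proposition}

\begin{proof}
Suppose that $\varphi\eta_T=\eta_{T'}$, and put $v=v(T)$. By Proposition \ref{eta}, the class $\eta_{T'}$ detects $\varphi(e_v)$, and its stabilizer $S$ in $\bG(F_v)$ contains both $K_v$ and $\varphi(K_v)$. The group $\bG$ is split over $F_v$ and simply connected. By a theorem of Tits \cite{Pr}, every proper open subgroup of $\bG(F_v)$ is compact. Since $K_v$ is a maximal compact subgroup, either $S=K_v$ or $S=\bG(F_v)$.

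If $S=K_v$, then $\varphi(e_v)\in\varphi(K_v)\subset K_v$. This contradicts Proposition \ref{eta}(3) for $T'$.

Now suppose that $S=\bG(F_v)$. We claim that $\varphi(e_v)$ is conjugate to $e_v$ in $\bG(F_v)$. In type $F_4$ this is clear, since $\Gad=\bG$. In type $B_n$ we have $\Gad=\SO(V)$, and the image of $\bG(F_v)$ in $\SO(V)(F_v)$ is the kernel of the spinor norm. The spinor norm is already surjective on $\SO(W)(F_v)$ \cite[91:6]{OM}. This subgroup fixes $\iota$, because $\iota$ is central in $\Spin(W)$. So $\varphi$ acts on $\iota$ as an element of $\bG(F_v)$ does, which proves the claim. Since $\eta_{T'}$ is fixed by $\bG(F_v)$, it follows that $\eta_{T'}$ detects $e_v\in K_v$. This again contradicts Proposition \ref{eta}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{coh}]
Choose pairwise disjoint sets $T_1,T_2,\dots$ of $r+1$ good places, and put $\eta_i=\eta_{T_i}$. These classes are reductions of integral classes. By Propositions \ref{eta} and \ref{separate}, they are nonzero and lie in distinct orbits of $\Gad(F)$. In particular, the $\F_2$-vector space $\cH$ is infinite.
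\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $i\geq1$ let $U_i=U_{T_i}$. By Lemma \ref{realize}, there is a smoothing $h_i:N_i\to M_{U_i}$ with $\kappa(N_i,h_i)=\bar y_{T_i}$. We also put $U_0=K$, $N_0=M_K$, $h_0=\mathrm{id}$ and $\eta_0=0$. Since $N_0$ covers $M$, it suffices to show that $N_i$ and $N_k$ are PL commensurable only if $i=k$.

Let $g:N\to N'$ be a PL homeomorphism from a finite cover of $N_i$ to a finite cover of $N_k$. Lift $h_i$ and $h_k$ to homeomorphisms
\[
h:N\to\Lambda\backslash X,\qquad h':N'\to\Lambda'\backslash X,
\]
where $\Lambda$ and $\Lambda'$ have finite index in $\Gamma_{U_i}$ and $\Gamma_{U_k}$, viewed as groups of isometries of $X$. By Mostow rigidity \cite{Mo}, the map $h'gh^{-1}$ is homotopic to the map induced by an isometry $\varphi$ of $X$ with $\varphi\Lambda\varphi^{-1}=\Lambda'$. This isometry commensurates $\pi_1M$, so $\varphi\in\Gad(F)$.

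By Theorem \ref{csp}, we may pass to further finite covers and assume that $\Lambda=\Gamma_U$ for a level $U\subset U_i$ with $\varphi(U)\subset U_k$. Then $\Lambda'=\Gamma_{\varphi(U)}$, and the induced map is the isometry $\varphi:M_U\to M_{\varphi(U)}$ of Section \ref{arith}. The smoothings $(N,\varphi h)$ and $(N',h')$ of $M_{\varphi(U)}$ satisfy the hypothesis of Lemma \ref{rigid}. Hence
\[
\kappa(N,\varphi h)=\kappa(N',h').
\]
By naturality of $\kappa$, the left side represents $\varphi\eta_i$ and the right side represents $\eta_k$. The classes $\eta_0,\eta_1,\eta_2,\dots$ lie in distinct orbits of $\Gad(F)$, so $i=k$.
\end{proof}

\begin{thebibliography}{FJ93}

\bibitem[BGS]{BGS} W.~Ballmann, M.~Gromov and V.~Schroeder, {\em Manifolds of nonpositive curvature}, Progress in Mathematics 61, Birkh\"auser, 1985.

\bibitem[Bo]{Bo} A.~Borel, Density and maximality of arithmetic subgroups, {\em J. Reine Angew. Math.} 224 (1966), 78--89.

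\bibitem[CE]{CE} F.~Calegari and M.~Emerton, Homological stability for completed homology, {\em Math. Ann.} 364 (2016), 1025--1041.

\bibitem[De]{De} P.~Deligne, Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques, {\em C. R. Acad. Sci. Paris S\'er. A} 287 (1978), 203--208.

\bibitem[FJ89]{FJ89} F.~T.~Farrell and L.~E.~Jones, Negatively curved manifolds with exotic smooth structures, {\em J. Amer. Math. Soc.} 2 (1989), 899--908.

\bibitem[FJ93]{FJ93} F.~T.~Farrell and L.~E.~Jones, Topological rigidity for compact non-positively curved manifolds, {\em Proc. Sympos. Pure Math.} 54, Part 3 (1993), 229--274.

\bibitem[FKS]{FKS} D.~Fisher, B.~Kalinin and R.~Spatzier, Global rigidity of higher rank Anosov actions on tori and nilmanifolds, with an appendix by J.~F.~Davis, {\em J. Amer. Math. Soc.} 26 (2013), 167--198.

\bibitem[GJZ]{GJZ} F.~Grunewald, A.~Jaikin-Zapirain and P.~A.~Zalesskii, Cohomological goodness and the profinite completion of Bianchi groups, {\em Duke Math. J.} 144 (2008), 53--72.

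\bibitem[Hi]{Hi} R.~M.~Hill, Non-residually finite extensions of arithmetic groups, {\em Res. Number Theory} 5 (2019); arXiv:1807.11449.

\bibitem[KS]{KS} R.~C.~Kirby and L.~C.~Siebenmann, {\em Foundational essays on topological manifolds, smoothings, and triangulations}, Annals of Mathematics Studies 88, Princeton, 1977.

\bibitem[Kn]{Kn} M.~Kneser, Normalteiler ganzzahliger Spingruppen, {\em J. Reine Angew. Math.} 311/312 (1979), 191--214.

\bibitem[MM]{MM} I.~Madsen and R.~J.~Milgram, {\em The classifying spaces for surgery and cobordism of manifolds}, Annals of Mathematics Studies 92, Princeton, 1979.

\bibitem[Ma]{Ma} G.~A.~Margulis, {\em Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mo]{Mo} G.~D.~Mostow, {\em Strong rigidity of locally symmetric spaces}, Annals of Mathematics Studies 78, Princeton, 1973.

\bibitem[Ok]{Ok} B.~Okun, Exotic smooth structures on nonpositively curved symmetric spaces, {\em Algebr. Geom. Topol.} 2 (2002), 381--389.

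\bibitem[OM]{OM} O.~T.~O'Meara, {\em Introduction to quadratic forms}, Springer, 1963.

\bibitem[On]{On} P.~Ontaneda, Hyperbolic manifolds with negatively curved exotic triangulations in dimension six, {\em J. Differential Geom.} 40 (1994), 7--22.

\bibitem[PlR]{PlR} V.~Platonov and A.~Rapinchuk, {\em Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Pr]{Pr} G.~Prasad, Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits, {\em Bull. Soc. Math. France} 110 (1982), 197--202.

\bibitem[PR96]{PR96} G.~Prasad and A.~S.~Rapinchuk, Computation of the metaplectic kernel, {\em Publ. Math. IH\'ES} 84 (1996), 91--187.

\bibitem[PR10]{PR10} G.~Prasad and A.~S.~Rapinchuk, Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre, in {\em Collected papers of John Milnor V}, Amer. Math. Soc., 2010; arXiv:0809.1622.

\bibitem[Qu]{Qu} D.~Quillen, The Adams conjecture, {\em Topology} 10 (1971), 67--80.

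\bibitem[St]{St} R.~Steinberg, Generators, relations and coverings of algebraic groups, II, {\em J. Algebra} 71 (1981), 527--543.

\bibitem[Wa]{Wa} C.~T.~C.~Wall, {\em Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem[Yo]{Yo} I.~Yokota, {\em Exceptional Lie groups}, arXiv:0902.0431.

\end{thebibliography}

\end{document}
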